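\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\SL}{\operatorname{SL}}

\begin{document}

\title[Tails of Margulis functions]{Tails of Margulis functions and the values of all irrational ternary quadratic forms}
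\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an asymptotic formula for the number of integral vectors $v$ with $\|v\|\le T$ and $a<Q(v)<b$, for every irrational indefinite ternary quadratic form $Q$. No Diophantine condition is imposed. The formula contains an explicit secondary term, attached to the best rational approximation of $Q$ at scale $T$. It yields a necessary and sufficient condition for the linear asymptotic that W.~Kim proved for forms that are not extremely well approximable. In particular, that asymptotic holds when the distance from $Q$ to the rational forms of height $h$ is at least $\exp(-o(h^{1/4}))$, and here $o$ cannot be replaced by $O$.

The main tool is an elementary tail estimate for the Margulis $\alpha$-function along expanding translates of a unipotent orbit in $\SL_3(\R)/\SL_3(\Z)$.
\end{abstract}

\maketitle

\section{Introduction}

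Let $Q$ be a nondegenerate indefinite quadratic form in $n\ge3$ variables which is \emph{irrational}, meaning that no nonzero multiple of it has rational coefficients. By Margulis' solution of the Oppenheim conjecture \cite{Mar89}, $Q(\Z^n)$ is dense in $\R$. The quantitative problem is to find, for $a<b$, the growth of
\[
N_Q(a,b,T)=\#(\Z^n\cap\cB_T),\qquad \cB_T=\{v\in\R^n:\|v\|\le T,\ a<Q(v)<b\},
\]
where $\|\cdot\|$ is the Euclidean norm. The volume of $\cB_T$ is asymptotic to $\sC_Q(b-a)T^{n-2}$ for a constant $\sC_Q>0$. Dani and Margulis \cite{DM93} proved that this is an asymptotic lower bound for $N_Q$. Eskin, Margulis and Mozes \cite{EMM98} proved the matching upper bound outside the signatures $(2,1)$ and $(2,2)$, and found counterexamples in those two. They later treated signature $(2,2)$ under a Diophantine condition \cite{EMM05}.

From now on $n=3$. After scaling, $Q$ has signature $(2,1)$ and its symmetric matrix has determinant $-1$. We call such forms \emph{normalized}. Let $\cE_Q$ be the union of the rational lines on which $Q$ vanishes and the rational planes on which $Q$ is degenerate. For irrational $Q$ the limit
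\[
\sI_Q(a,b)=\lim_{T\to\infty}T^{-1}\#(\Z^3\cap\cE_Q\cap\cB_T)
\]
exists (see \S\ref{ss:EQ}). Kim \cite{Kim24} proved that
\begin{equation}\label{eq:linear}
\lim_{T\to\infty}\frac{N_Q(a,b,T)}{T}=\sC_Q(b-a)+\sI_Q(a,b)
\end{equation}
if $Q$ is not \emph{extremely well approximable} (EWA), that is, if the distance from $Q$ to the rational forms of height $h$ is bounded below by a fixed power of $h^{-1}$.

In this paper we determine exactly which forms satisfy \eqref{eq:linear}, and we find the asymptotic of $N_Q$ for all the other irrational forms.

\begin{defi}
Let $\cF$ be the set of forms $F(v)={}^tvA_Fv$ of signature $(2,1)$ whose symmetric matrix $A_F$ has coprime integer entries. Put $h(F)=|\det A_F|^{1/3}$ and $\bar F=F/h(F)$. Let $F^\dagger\in\cF$ be the form whose matrix is a positive multiple of $A_F^{-1}$. Define
\begin{gather*}
\sigma_p(F)=\lim_{k\to\infty}p^{-2k}\#\{x\in(\Z/p^k\Z)^3:\ p\nmid x,\ F(x)\equiv0 \bmod p^k\},\\
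c(F)=\frac1{2h(F)}\prod_p\sigma_p(F),\qquad \fc(F)=c(F)+c(F^\dagger).
\end{gather*}
Writing $\|\cdot\|$ for the largest absolute value of a matrix entry, we set
\[
\beta(Q)=\limsup_{F\in\cF,\ h(F)\to\infty}\ \fc(F)\,\log^+\frac1{\|Q-\bar F\|}\ \in[0,\infty].
\]
\end{defi}

The number $c(F)$ is the density of the primitive zeros of $F$ on its light cone. The weight $\fc(F)$ vanishes when $F$ is anisotropic over $\mathbb Q$.

\begin{thm}[Criterion]\label{thm:criterion}
Let $Q$ be a normalized irrational form and let $a<b$. Then
\[
\liminf_{T\to\infty}\frac{N_Q(a,b,T)}{T}=\sC_Q(b-a)+\sI_Q(a,b),
\]
and \eqref{eq:linear} holds if $\beta(Q)=0$. If $a<0<b$, then
\[
\limsup_{T\to\infty}\frac{N_Q(a,b,T)}{T}-\liminf_{T\to\infty}\frac{N_Q(a,b,T)}{T}\asymp\beta(Q),
\]
with constants depending only on $a$, $b$ and $\|Q\|$. In particular, \eqref{eq:linear} holds for all $a<b$ if and only if $\beta(Q)=0$.
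\end{thm}

In terms of the height alone, the threshold is as follows.

\begin{thm}[Critical exponent]\label{thm:exponent}
We have $\fc(F)\ll h(F)^{-1/4}$ for all $F\in\cF$, with an absolute constant. Hence \eqref{eq:linear} holds for all $a<b$ if $Q$ is irrational and
\begin{equation}\label{eq:quarter}
\limsup_{h(F)\to\infty}\ h(F)^{-1/4}\log^+\frac1{\|Q-\bar F\|}
\end{equation}
is zero. There is an irrational $Q$ for which \eqref{eq:quarter} equals $1$ and $N_Q(a,b,T)/T$ is bounded but does not converge, for every $a<0<b$.
\end{thm}

Both theorems come from a formula that holds without any Diophantine condition. For a form $P$, let $\ell_{P,m}$ be the Leray measure on $\{P=m\}$, that is, area divided by $\|\nabla P\|$. For an integer $d\ge1$, define $\sigma_p(F,d)$ and $c(F,d)$ in the same way as $\sigma_p(F)$ and $c(F)$, counting only those $x$ with $\gcd(A_Fx,p^k)=\gcd(d,p^k)$. Then $c(F)=\sum_dc(F,d)$, and the sum is finite. Consider the measure
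\[
\nu_F=\sum_{d\ge1}c(F,d)\sum_{y\in\Z}\ell_{\bar F,\,(h(F)y/d)^2}.
\]

\begin{thm}[Complete count]\label{thm:count}
Let $Q$ be a normalized irrational form and let $a<b$. For large $T$ there is at most one $F\in\cF$ with
\begin{equation}\label{eq:resonance}
h(F)\le(\log T)^{20},\qquad \|Q-\bar F\|\le(\log T)^{20}\,T^{-2}.
\end{equation}
Put $\sR(T)=\nu_F(\cB_T)\log T$ if such an $F$ exists, and $\sR(T)=0$ otherwise. Then
\[
N_Q(a,b,T)=\big(\sC_Q(b-a)+\sI_Q(a,b)\big)T+\sR(T)+o(T).
\]
\end{thm}

The term $\sR(T)$ counts points on the rational tangent planes of the cone $F=0$.

\begin{remark}
Let $Q$ be proportional to $x_1^2+x_2^2-\xi x_3^2$, where $\xi>0$ is irrational with convergents $p_n/q_n$. If $\beta(Q)>0$, there are infinitely many isotropic $F$ with $-\log\|Q-\bar F\|\gg h(F)^{1/4}$. By integrality, all but finitely many of them have the shape $q_n(x_1^2+x_2^2)-p_nx_3^2$. So \eqref{eq:linear} holds whenever $\log q_{n+1}=o(q_n^{1/4})$. This includes Liouville numbers $\xi$, for which $Q$ is EWA. It also holds if only finitely many $q_n$ are sums of two squares, however fast $q_n$ grows.
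\end{remark}

\subsection{Tails of Margulis functions}
Let $G=\SL_3(\R)$ and let $X=G/\SL_3(\Z)$ be the space of unimodular lattices. For $\Lambda\in X$ with dual lattice $\Lambda^*$, put
\[
\alpha_1(\Lambda)=\max_{0\ne v\in\Lambda}\|v\|^{-1},\qquad \alpha(\Lambda)=\max\{\alpha_1(\Lambda),\alpha_1(\Lambda^*)\}.
\]
Every normalized form is $Q_0\circ g$ for some $g\in G$, where $Q_0(x)=x_2^2-2x_1x_3$. The group $H=\operatorname{SO}(Q_0)^\circ$ contains
\[
a_t=\begin{pmatrix}e^t&&\\&1&\\&&e^{-t}\end{pmatrix},\qquad
u_r=\begin{pmatrix}1&r&r^2/2\\&1&r\\&&1\end{pmatrix}.
\]
The set of $r\in[-1,1]$ with $\alpha(a_tu_r\Lambda)\ge L$ has measure $O_\Lambda(L^{-1})$, which just fails to give uniform integrability. Our main technical result says that this bound can be improved unless a single rational form is in the way.

\begin{thm}[Tail estimate]\label{thm:tail}
Let $g\in G$ and $Q=Q_0\circ g$. Let $R$ be large in terms of $\|g\|$, and suppose that $R^{100}\le\min(L,e^t/L)$. Then at least one of the following holds.
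\begin{enumerate}
\item $|\{r\in[-1,1]:\alpha_1(a_tu_rg\Z^3)\ge L\}|\le L^{-1}R^{-1}$.
\item There is $F\in\cF$ with $h(F)\le R^{41}$ and $\|Q-\bar F\|\le R^{62}e^{-2t}$.
\end{enumerate}
\end{thm}

The point is that $R$ may stay bounded as $t\to\infty$, and that no power of $t$ is lost in (2). This matters because the forms that obstruct \eqref{eq:linear} have height $O(t^4)$.

\subsection{Related results}
The closest work is \cite{Kim24}, which obtains \eqref{eq:linear} from a moment bound proved by iterating a Margulis inequality. Lindenstrauss, Mohammadi, Wang and Yang \cite{LMWY25} obtained a power-saving error term, under a polynomial Diophantine condition on the forms of height up to a small power of $T$. Our error term carries no rate, so Theorem~\ref{thm:count} does not contain theirs. Neither paper gives an asymptotic when \eqref{eq:resonance} has a solution with $\|Q-\bar F\|$ of size about $T^{-2}$. Kim and Oh \cite{KO26} recently reproved the theorem of \cite{EMM05}, under the same Diophantine condition. The growth $T\log T$ on a single hyperboloid ruled by rational lines was established by Oh and Shah \cite{OS14}.

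Several ideas below are borrowed. The reduction to Siegel transforms is that of \cite{DM93,EMM98}, and the removal of nearly null subspaces from $\alpha$ goes back to \cite{EMM05}. The observation that five nearly null vectors produce a nearby rational form is central in \cite{Kim24}; we implement it by a determinant, in the manner of \cite{BP89}. The last step in the proof of Theorem~\ref{thm:tail} is a form of the linearization method of \cite{DM93}. Lemma~\ref{lem:zeros} is a variant of the uniform counts on conics in \cite{Sof14,HB22}. Up to a divisor function, the bound for $c(F)$ in Lemma~\ref{lem:weights} follows from \cite{BHB05}.

\subsection{Structure of the paper}
Section~2 fixes notation and outlines the argument. Section~3 proves the basic non-divergence bound, and Section~4 proves Theorem~\ref{thm:tail}. Section~5 counts points on the tangent planes of an integral form. Section~6 counts the remaining points. The three main theorems are deduced in Section~7.

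\section{Preliminaries and overview of the proofs}

\subsection{Conventions}
Implied constants may depend on $a$, $b$, upper bounds for $\|Q\|$ and $\|g\|$, and a given test function. Exponents written $O(1)$ are absolute. The notation $o(\cdot)$ and the phrase ``large $T$'' may depend on $Q$ itself. We write $F(v,w)={}^tvA_Fw$, and
\[
e(s)=(s^2/2,s,1),\qquad \rho(x)=-x_2/x_3 .
\]

We use the Remez inequality (see \cite[Proposition 3.2]{KM98}). If $p$ is the maximum of the absolute values of finitely many polynomials of degree at most $k$, not all zero, and $I$ is an interval, then
\begin{equation}\label{eq:remez}
|\{r\in I:p(r)\le\eta\sup\nolimits_Ip\}|\ll_k\eta^{1/k}|I|.
\end{equation}
We also use two standard facts from the geometry of numbers. Every $\Lambda\in X$ has a basis of vectors of norm $O(\alpha(\Lambda))$. If a symmetric convex set of dimension $k\le3$ contains $k$ independent points of a lattice of rank $k$, then it contains $O(\text{volume}/\text{covolume})$ lattice points.

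Let $g^*={}^tg^{-1}$, and let $Q^*$ be the form whose matrix is inverse to that of $Q$. The isometry $J(x_1,x_2,x_3)=(x_3,-x_2,x_1)$ lies in $G$ and preserves $Q_0$. If $Q=Q_0\circ g$, then
\begin{equation}\label{eq:dual}
(a_tu_rg)^*=Ja_tu_r(Jg^*),\qquad Q^*=Q_0\circ(Jg^*).
\end{equation}
Thus every statement about short vectors has a counterpart for the dual lattice. A rational plane $u^\perp$, with $u\in\Z^3$ primitive, has covolume $\|g^*u\|$ in $g\Z^3$. It is degenerate for $Q$ exactly when $Q^*(u)=0$. Note also that $\overline{F^\dagger}=\bar F^*$ and $h(F^\dagger)\le h(F)^2$.

\subsection{Approximation by integral forms}

\begin{lem}\label{lem:conic}
If $\det P=-1$ and $|P(e(s))|\le\eta\le1$ for all $|s|\le1$, then $\|P-Q_0\|\ll\eta$.
\end{lem}
\begin{proof}
The linear map sending $P$ to the quartic $P(e(s))$ has kernel $\R Q_0$. So $P=\lambda Q_0+O(\eta)$ for some $\lambda\in\R$. Taking determinants shows first that $\lambda\ll1$, and then that $\lambda^3=1+O(\eta)$.
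\end{proof}

\begin{lem}[Separation]\label{lem:sep}
Let $F,F'\in\cF$ be distinct.
\begin{enumerate}
\item If $\|\bar F\|\ll1$, then $\|\bar F-\bar F'\|\gg(h(F)h(F'))^{-1}$.
\item If $\gamma\in G$, $\alpha(\gamma\Z^3)\le A$ and $h(F),h(F')\le N$, then
\[
\max\big(\|\bar F\circ\gamma^{-1}-Q_0\|,\|\bar F'\circ\gamma^{-1}-Q_0\|\big)\gg N^{-2}A^{-4}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
In any basis of $\Z^3$, the Gram matrices $(f_{ij})$ and $(f'_{ij})$ of $F$ and $F'$ are integral and not proportional. So some $|f_{ij}f'_{kl}-f_{kl}f'_{ij}|$ is at least $1$. The standard basis gives (1). For (2), suppose that the maximum is $\eta\le1$, and use a basis whose image under $\gamma$ has norms $O(A)$. The Gram matrices of $\bar F$ and $\bar F'$ then have size $O(A^2)$ and differ by $O(\eta A^2)$. Hence $1\ll N^2A^4\eta$.
\end{proof}

Put
\[
\omega_F(T)=\max\big(h(F),\,T^2\|Q-\bar F\|\big),\qquad \omega(T)=\min_{F\in\cF}\omega_F(T).
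\]
Only finitely many $F$ have $\omega_F(T)$ below a given bound. So the minimum is attained, and $\omega(T)\to\infty$ when $Q$ is irrational. By Lemma~\ref{lem:sep}(1), for large $T$,
\begin{equation}\label{eq:unique}
\text{at most one $F\in\cF$ satisfies $\omega_F(T)\le T^{1/3}$.}
\end{equation}

\subsection{Exceptional subspaces of $Q$}\label{ss:EQ}
The following facts are from \cite{Kim24}. Five rational points on a nondegenerate conic determine it over $\mathbb Q$. Applied to $Q$ and $Q^*$, this shows that for irrational $Q$ the set $\cE_Q$ consists of at most four lines and four planes. On such a plane $Q$ is the square of a linear form, so $a<Q<b$ cuts out at most two parallel strips. The number of lattice points of norm at most $T$ in a strip is $(\text{const}+o(1))T$. This follows from Weyl's theorem if the direction is irrational, and is clear otherwise. Two distinct degenerate planes meet in a non-isotropic line, which contributes $O(1)$. Hence $\sI_Q(a,b)$ exists.

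\subsection{Outline}
We work in the shell $\cB_T'=\cB_T\setminus\cB_{T/2}$. Let $F$ be the form minimizing $\omega_F(T)$. We enlarge $\cE_Q$ by the planes tangent to $F=0$ at primitive zeros $v$ with $W\le\|v\|\le T/W$, where $W$ is a fixed power of $\omega(T)$. Inside the shell these planes are disjoint, and a direct count of their points gives the secondary term. Once they are removed, Theorem~\ref{thm:tail} makes the Siegel transform uniformly integrable, so the remaining points are counted by the volume.

\section{Linear actions and non-divergence}

We have
\begin{equation}\label{eq:action}
a_tu_rx=\big(e^t(x_1+rx_2+\tfrac12r^2x_3),\ x_2+rx_3,\ e^{-t}x_3\big).
\end{equation}

\begin{lem}\label{lem:vector}
Let $x\ne0$, $t\ge0$ and $L\ge1$. The set of $r\in[-1,1]$ with $\|a_tu_rx\|\le1/L$ has measure $O((Le^t\|x\|)^{-1/2})$. If it is nonempty, then $\|x\|\ll e^t/L$ and $|Q_0(x)|\le L^{-2}$.
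\end{lem}
\begin{proof}
Apply \eqref{eq:remez} to the first coordinate in \eqref{eq:action}. The last assertion holds because $Q_0$ is $H$-invariant and $|Q_0|\le\|\cdot\|^2$.
\end{proof}

\begin{lem}\label{lem:step}
For all $\Lambda\in X$ and $L\ge1$, with an absolute constant,
\[
|\{r\in[-1,1]:\alpha(a_{\log L}u_r\Lambda)\ge L\}|\ll L^{-1}\alpha(\Lambda)^{1/2}.
\]
\end{lem}
\begin{proof}
By \eqref{eq:dual} it is enough to treat $\alpha_1$. Put $A=\alpha(\Lambda)$. We may assume that $A\le L^2$. By Lemma~\ref{lem:vector}, only primitive $x\in\Lambda$ with $A^{-1}\le\|x\|\ll1$ and $|Q_0(x)|\le L^{-2}$ contribute, and each contributes $O(L^{-1}\|x\|^{-1/2})$. If these vectors span $\R^3$, there are $O(1)$ of them and we are done.

Otherwise they lie in a $\Lambda$-rational plane $\Pi$, whose covolume is at least $1/A$. The plane $\Pi$ meets the two-dimensional subspace on which $Q_0=\|\cdot\|^2$. So $Q_0|_\Pi=s_1^2+\lambda s_2^2$ in suitable orthonormal coordinates. Hence $\{x\in\Pi:|Q_0(x)|\le L^{-2}\}$ lies in two symmetric strips of width at most $2/L$. It therefore contains $O(1+Ay/L)$ primitive vectors of norm at most $y$. Summing over dyadic $y$ with $A^{-1}\ll y\ll1$ gives the bound
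\[
L^{-1}\sum_yy^{-1/2}(1+Ay/L)\ll L^{-1}(A^{1/2}+A/L)\ll L^{-1}A^{1/2}.\qedhere
\]
\end{proof}

Let $\Delta\in X$ and $1\le L\le e^t$, and put $\tau=t-\log L$. Divide $[-1,1]$ into equal intervals $I$ of length between $e^{-\tau}/2$ and $e^{-\tau}$, with midpoints $r_I$. Put $\Lambda_I=a_\tau u_{r_I}\Delta$. For $r=r_I+e^{-\tau}r'\in I$ we have $a_\tau u_r\Delta=u_{r'}\Lambda_I$. Hence $\alpha(a_\tau u_r\Delta)\asymp\alpha(\Lambda_I)$ on $I$, and Lemma~\ref{lem:step} gives
\begin{equation}\label{eq:local}
|\{r\in I:\alpha(a_tu_r\Delta)\ge L\}|\ll|I|\,L^{-1}\alpha(\Lambda_I)^{1/2}.
\end{equation}

\begin{prop}\label{prop:weak}
For all $\Delta\in X$, $t\ge0$ and $L\ge1$, with an absolute constant,
\[
|\{r\in[-1,1]:\alpha(a_tu_r\Delta)\ge L\}|\ll\alpha(\Delta)^{3/2}L^{-1}.
\]
\end{prop}
\begin{proof}
Let $\Psi(t)=\sup_{0\le\tau\le t}\int_{-1}^1\alpha(a_\tau u_r\Delta)^{1/2}dr$, which is finite. For $L\le e^t$, summing \eqref{eq:local} bounds the measure by $O(\Psi(t)/L)$. For $L>e^t$ the set is empty unless $L\ll e^t\alpha(\Delta)$. In that case Lemma~\ref{lem:step} bounds its measure by $O(e^{-t}\alpha(\Delta)^{1/2})=O(\alpha(\Delta)^{3/2}/L)$. Integrating these bounds gives, for every $L_0\ge1$,
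\[
\Psi(t)\le2L_0^{1/2}+O\big(L_0^{-1/2}(\Psi(t)+\alpha(\Delta)^{3/2})\big).
\]
Taking $L_0$ to be a large constant gives $\Psi(t)\ll\alpha(\Delta)^{3/2}$, and the claim follows.
\end{proof}

\section{Proof of the tail estimate}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
Put $\Delta=g\Z^3$, and let $\cA$ be the set in (1). Assume that $|\cA|>(LR)^{-1}$. We keep the notation $\tau,I,\Lambda_I$ of \eqref{eq:local}.

\smallskip
\textbf{Step 1. Many nearly null vectors.}
Call $I$ \emph{marked} if it meets $\cA$ and $\alpha(\Lambda_I)\le R^3$. By \eqref{eq:local} and Proposition~\ref{prop:weak}, the intervals with $\alpha(\Lambda_I)>R^3$ contribute $O(L^{-1}R^{-3/2})$ to $|\cA|$. A marked interval contributes $O(|I|L^{-1}R^{3/2})$. So the marked intervals have total length $\gg R^{-5/2}$, and hence at least $R^{-3}$.

For a marked $I$, choose $r\in I$ and $0\ne v\in\Delta$ with $\|a_tu_rv\|\le1/L$. The vector $x=a_\tau u_rv$ satisfies
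\[
|x_1|\le L^{-2},\qquad |x_2|\le L^{-1},\qquad |x_3|\le1,\qquad \|x\|\gg R^{-3}.
\]
Thus $|x_3|\gg R^{-3}$ and $|x_2|\le|x_3|$. By \eqref{eq:action},
\begin{equation}\label{eq:marked}
R^{-3}e^\tau\ll|v_3|\le e^\tau,\qquad\operatorname{dist}(\rho(v),I)\le e^{-\tau},\qquad|Q_0(v)|\le L^{-2}.
\end{equation}

\smallskip
\textbf{Step 2. Local rational forms.}
Put $\sigma=\tau-4\log R\ge0$ and $g_r=a_\sigma u_rg$. Group the intervals into $O(e^\sigma)$ blocks of consecutive intervals, each block of length at most $e^{-\sigma}$. Let $E$ be the union of the blocks containing at least $100$ marked intervals. The marked intervals outside $E$ have total length $O(R^{-4})$, so $|E|\gg R^{-3}$.

Let $r\in E$. In the block of $r$, choose five marked intervals at mutual distance at least $3e^{-\tau}$. Let $gm_1,\dots,gm_5$ be their vectors from Step~1, where $m_i\in\Z^3$. By \eqref{eq:marked},
\[
g_rm_i=\lambda_i\big(e(s_i)+O(L^{-2})\big),
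\]
where $1\le|\lambda_i|\le R^4$, $|s_i|\le2$, and $|s_i-s_j|\ge R^{-4}$ for $i\ne j$.

Let $\mathsf v(x)\in\R^6$ be the vector of quadratic monomials in $x$. The quadratic form
\[
P(x)=\det\big(\mathsf v(m_1),\dots,\mathsf v(m_5),\mathsf v(x)\big)
\]
has integer coefficients. Since $G$ acts on $\R^6$ with determinant one, $P\circ g_r^{-1}$ is given by the same determinant with $g_rm_i$ in place of $m_i$. Use the basis $x_3^2,x_2x_3,x_2^2,x_1x_2,x_1^2,Q_0$ of the quadratic forms. At $e(s)$ it takes the values $1,s,s^2,s^3/2,s^4/4,0$. Hence
\[
P\circ g_r^{-1}=\Big(\prod_i\lambda_i^2\Big)\big(c\,V\,Q_0+O(L^{-2})\big),\qquad V=\prod_{i<j}(s_i-s_j),
\]
where $c\ne0$ is absolute and $R^{-40}\le|V|\ll1$. So $\pm2P$ is a positive integer multiple of a form $F_r\in\cF$. Writing $p_F(r)=\|\bar F\circ g_r^{-1}-Q_0\|$, we have
\begin{equation}\label{eq:Fr}
h(F_r)\le R^{41},\qquad p_{F_r}(r)\le\eta:=R^{41}L^{-2}.
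\end{equation}

\smallskip
\textbf{Step 3. A single rational form.}
Let $\Omega=\{r\in[-1,1]:\alpha(g_r\Z^3)>R^4\}$. This set is open in $[-1,1]$ and has measure $O(R^{-4})$. Remove from $E$ every subinterval of $[-1,1]$ of which more than half lies in $\Omega$. By the Hardy--Littlewood maximal inequality, the remaining set $E'$ has measure $\gg R^{-3}$. It is disjoint from $\Omega$.

Put $\eta_0=R^{-99}$, and consider only forms $F$ with $h(F)\le R^{41}$. By Lemma~\ref{lem:sep}(2),
\begin{equation}\label{eq:one}
\text{for $r\notin\Omega$, at most one $F$ satisfies $p_F(r)\le\eta_0$.}
\end{equation}
Each $p_F$ is a maximum of absolute values of polynomials of degree at most $4$.

Suppose that $\sup_{[-1,1]}p_F>\eta_0$ for every $F$. Consider the pairs $(F,I')$ in which $I'$ is a component of $\{r\in[-1,1]:p_F(r)\le\eta_0\}$ containing some $r\in E'$ with $F_r=F$. For such a pair $\sup_{I'}p_F=\eta_0$ and $|I'\setminus\Omega|\ge|I'|/2$. The sets $I'\setminus\Omega$ are pairwise disjoint by \eqref{eq:one}, so $\sum|I'|\le4$. Now \eqref{eq:Fr} and \eqref{eq:remez} give
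\[
R^{-3}\ll|E'|\ll(\eta/\eta_0)^{1/4}\le R^{-15},
\]
which is false for large $R$.

So some $F$ has $p_F\le\eta_0$ on all of $[-1,1]$. By \eqref{eq:one}, $F_r=F$ for every $r\in E'$. Thus $p_F\le\eta$ on $E'$, and \eqref{eq:remez} gives $p_F\ll R^{12}\eta$ on $[-1,1]$. The value of $\bar F\circ g_r^{-1}-Q_0$ at $(0,0,1)$ is $e^{2\sigma}\bar F(g^{-1}e(-r))$. Therefore
\[
|\bar F(g^{-1}e(s))|\ll R^{53}L^{-2}e^{-2\sigma}=R^{61}e^{-2t}\qquad(|s|\le1).
\]
Lemma~\ref{lem:conic} now gives (2).
\end{proof}

\section{Zeros and tangent planes of integral forms}

In this section $F\in\cF$, and we write $A=A_F$, $h=h(F)$ and $D=h^3$. Except in Lemma~\ref{lem:weights}, we assume that $\|\bar F\|\ll1$.

\subsection{Tangent planes}
Let $\cS$ be one of the two closed curves of unit null vectors of $F$. For $\theta\in\cS$, choose $n(\theta)$ continuously so that
\[
n(\theta)\cdot\theta=0,\qquad\bar F(n(\theta),\theta)=0,\qquad\bar F(n(\theta))=1.
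\]
Then $\|n(\theta)\|\asymp1$. There is a measure $\mu$ on $\cS$, comparable to arc length, such that for every $z\in\R$,
\begin{equation}\label{eq:ruling}
(\xi,\theta)\mapsto\xi\theta+zn(\theta)\quad\text{carries $d\xi\,d\mu(\theta)$ on $\R\times\cS$ to $\ell_{\bar F,z^2}$.}
\end{equation}
Indeed, for $Q_0$ the map $(\xi,s)\mapsto\xi e(s)+ze'(s)$ carries $\frac12d\xi\,ds$ to $\ell_{Q_0,z^2}$. The general case follows by applying an element of $G$, and rescaling and shifting $\xi$.

For a primitive zero $v$ of $F$, put $d(v)=\gcd(Av)$ and $\hat v=v/\|v\|$. The tangent plane $\Pi_v=(Av)^\perp$ has primitive normal $u=Av/d(v)$. The map $v\mapsto u$ is a bijection onto the primitive zeros of $F^\dagger$.

\begin{lem}\label{lem:plane}
Let $v$ be a primitive zero with $\hat v\in\cS$, and let $d=d(v)$. Then $d^2\mid D$, and there are real numbers $\xi_y$ with
\[
\Pi_v\cap\Z^3=\bigsqcup_{y\in\Z}\big\{\xi\hat v+(hy/d)\,n(\hat v):\ \xi\in\xi_y+\|v\|\Z\big\}.
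\]
Moreover $h^{-1/2}\|v\|\ll\|u\|\ll h\|v\|$.
\end{lem}
\begin{proof}
Extend $v$ to a basis $v,w$ of $\Pi_v\cap\Z^3$, and then to a basis $v,w,w'$ of $\Z^3$. We have $F(v,v)=F(v,w)=0$ and $F(v,w')=\pm d$. The Gram determinant gives $D=d^2F(w)$. Hence $d^2\mid D$ and $\bar F(w)=(h/d)^2$, which proves the formula. Finally, $\|u\|\asymp(h/d)\|v\|$ and $1\le d\le h^{3/2}$.
\end{proof}

\subsection{Counting zeros}

\begin{lem}\label{lem:zeros}
For every arc $\cI\subset\cS$, every $d\ge1$ and every $Y\ge1$, the number of primitive $v\in\Z^3$ with $\hat v\in\cI$, $d(v)=d$ and $\|v\|\le Y$ is
\[
c(F,d)\,\mu(\cI)\,Y+O\big(h^{O(1)}Y^{2/3}\big).
\]
\end{lem}
\begin{proof}
If $F$ is anisotropic, the count and $c(F,d)$ both vanish, the latter by Hasse--Minkowski. Otherwise $F$ has a nonzero integral zero $v$ with $\|v\|\ll\|F\|\ll h$, by \cite{Cas55}. Choose a coordinate vector $x$ with $F(v,x)\ne0$, and put
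\[
v'=2F(v,x)x-F(x)v,\qquad w=Av\times Av'.
\]
The integral matrix $M$ with columns $-F(w)v$, $2F(v,v')w$, $2F(v,v')v'$ has entries $O(h^{O(1)})$. It satisfies $F\circ M=\kappa P_0$, where $P_0=x_2^2-x_1x_3$ and $\kappa$ is a nonzero integer.

Put $\phi(y)=(y_1^2,y_1y_2,y_2^2)$ and $k(y)=\gcd(M\phi(y))$. After changing the sign of $M$ if necessary, each primitive zero over $\cS$ equals $M\phi(y)/k(y)$ for exactly two primitive $y\in\Z^2$. Let $d(y)$ be its invariant $d$. Then $k(y)d(y)=\gcd(AM\phi(y))$ divides $q=D|\det M|$. The $p$-parts $k_p,d_p$ of $k(y),d(y)$ depend only on the image of $y$ in $\mathbb P^1(\Z/p^{v_p(q)}\Z)$.

Let $\mathcal C=\{\xi\theta:0<\xi\le1,\ \theta\in\cI\}$ and $\mathcal R=\{y\in\R^2:M\phi(y)\in\mathcal C\}$. In each primitive class modulo $q$ we must count the primitive $y$ in $\sqrt{kY}\,\mathcal R$. The set $\mathcal R$ is semialgebraic of bounded complexity, and lies in a disc of radius $O(h^{O(1)})$ about $0$. By Davenport's Lipschitz principle \cite{Dav51} and M\"obius inversion, the total count is
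\[
\frac{Y\operatorname{area}(\mathcal R)}{2\zeta(2)}\,\mathbb E\big(k\,\mathbf 1_{d(y)=d}\big)+O\big(h^{O(1)}Y^{2/3}\big),
\]
where $\mathbb E$ is the average over the primitive classes modulo $q$. Here
\[
\operatorname{area}(\mathcal R)=\ell_{P_0,0}(M^{-1}\mathcal C)=\Big|\frac{\kappa}{\det M}\Big|\,\frac{\mu(\cI)}{h}.
\]

The density $\sigma_p(F,d)$ is the $p$-adic Leray measure of the corresponding set of primitive zeros. The primitive $p$-adic zeros of $P_0$ have Leray measure $1-p^{-2}$, spread uniformly over $\mathbb P^1(\mathbb Q_p)$. Applying $M$ multiplies this measure by $|\det M/\kappa|_p$, and dividing by $k_p$ multiplies it by $k_p$. Hence
\[
\sigma_p(F,d)=|\det M/\kappa|_p\,(1-p^{-2})\,\mathbb E\big(k_p\,\mathbf 1_{d_p=p^{v_p(d)}}\big).
\]
The Chinese remainder theorem and the product formula complete the proof.
\end{proof}

\begin{lem}\label{lem:weights}
We have $\fc(F)=\sum_d(1+d/h)\,c(F,d)$ and $\fc(F)\ll h^{-1/4}$, with an absolute constant.
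\end{lem}
\begin{proof}
The matrix $\bar A=A/h$ preserves volume and $\bar F^*\circ\bar A=\bar F$. So it carries $\ell_{\bar F,0}$ to $\ell_{\bar F^*,0}$. The primitive zeros $u=(h/d(v))\bar Av$ of $F^\dagger$ with $\|\bar A^{-1}u\|\le Y$ correspond to the primitive zeros $v$ of $F$ with $\|v\|\le d(v)Y/h$. Count both sets by Lemma~\ref{lem:zeros}, with $F$ fixed and $Y\to\infty$. This gives $c(F^\dagger)=\sum_d(d/h)c(F,d)$, and hence the identity.

Let the elementary divisors of $A$ be $1,D_1,D_1D_2$, so that $D=D_1^2D_2$. Passing to $F^\dagger$ interchanges $D_1$ and $D_2$. Put $i=v_p(D_1)$ and $j=v_p(D_2)$. For odd $p$, the form $F$ is equivalent over $\Z_p$ to
\[
\varepsilon_1x^2+p^i(\varepsilon_2y^2+p^j\varepsilon_3z^2)
\]
with units $\varepsilon_1,\varepsilon_2,\varepsilon_3$. Solving for $x$ gives
\begin{equation}\label{eq:sigmap}
\sigma_p(F)\ll p^{i/2}\iint_{\Z_p^2}|\varepsilon_2y^2+p^j\varepsilon_3z^2|_p^{-1/2}\,dy\,dz\ll(j+1)p^{i/2}.
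\end{equation}
Here we used the bound $\int_{\Z_p}|y^2-\lambda|_p^{-1/2}dy\ll1+v_p(\lambda)$ for $0\ne\lambda\in\Z_p$. It is uniform in $p$, and follows by splitting the integral according to $|y|_p$. For $p=2$ the form is diagonal on a sublattice of index at most $2$. This changes the exponents by $O(1)$, so the final bound in \eqref{eq:sigmap} remains true.

If $p$ is odd and $j=0$, substitute $x=p^{\lceil i/2\rceil}x'$ and count the zeros modulo $p$ with $(y,z)\not\equiv0$, all of which are nonsingular. This gives
\begin{equation}\label{eq:jzero}
\sigma_p(F)=p^{i/2}(1-p^{-2})\ \ (i\text{ even}),\qquad\sigma_p(F)\le2p^{(i-1)/2}\ \ (i\text{ odd}).
\end{equation}
By \eqref{eq:sigmap} and \eqref{eq:jzero}, we have $\sigma_p(F)\ll p^{i/2+j/12}$ for every $p$, with constant $1$ when $p$ exceeds an absolute bound. Hence
\[
c(F)\ll D_1^{-1/6}D_2^{-1/4},\qquad c(F^\dagger)\ll D_2^{-1/6}D_1^{-1/4}.
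\]
Both right-hand sides are at most $(D_1^2D_2)^{-1/12}=h^{-1/4}$.
\end{proof}

\subsection{Size of the secondary term}

\begin{prop}\label{prop:nu}
Let $T$ be large and $\omega_F(T)\le T^{1/3}$. Put $S=T^2\|Q-\bar F\|$. Then
\[
\nu_F(\cB_T)\ll\fc(F)(1+S)^{-1/8}\,T\ll\omega_F(T)^{-1/8}\,T.
\]
If $a<0<b$, there is $c_1>0$, depending only on $a,b,\|Q\|$, such that $\nu_F(\cB_T)\gg\fc(F)T$ whenever $S\le c_1$.
\end{prop}
\begin{proof}
Fix $d$, and put $\lambda=h/d$ and $\eps=\|Q-\bar F\|$. Let $w=\xi\theta+zn(\theta)\in\cB_T$. Then $|\xi|\le T$ and $z^2=\bar F(w)\ll1+S$. Also
\[
Q(w)=z^2+\xi^2Q(\theta)+O(\eps T|z|)=z^2+\xi^2Q(\theta)+O(1).
\]
So, with $q=T^2Q(\theta)$ and $s=\xi/T$, we have $|z^2+qs^2|\le C$ for some $C\ll1$. We claim that
\begin{equation}\label{eq:ysum}
\sum_{y\in\Z}|\{s\in[-1,1]:|\lambda^2y^2+qs^2|\le C\}|\ll(1+\lambda^{-1})(1+|q|)^{-1/4}.
\end{equation}
For each $s$ there are $O(1+\lambda^{-1})$ admissible $y$. This handles the case $|q|\le1$, and the range $|s|\le|q|^{-1/4}$ when $|q|>1$. In the remaining range each $y$ contributes $O(|q|^{-3/4})$, and only $O(1+|q|^{1/2}\lambda^{-1})$ values of $y$ occur. This proves \eqref{eq:ysum}.

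Cover $\cS$ by two charts of the kind used in Lemma~\ref{lem:conic}, interchanged by $J$. In each chart, $Q(\theta)$ is comparable to a quartic polynomial whose supremum is $\gg\eps$ by that lemma. So \eqref{eq:remez} gives $\mu\{\theta:|Q(\theta)|\le\eta\eps\}\ll\eta^{1/4}$. Taking $\eta=S^{-1/2}$ when $S\ge1$, we find that
\[
\int_\cS(1+T^2|Q(\theta)|)^{-1/4}d\mu(\theta)\ll(1+S)^{-1/8}.
\]
The upper bounds now follow from \eqref{eq:ruling} and Lemma~\ref{lem:weights}.

Suppose that $a<0<b$ and that $S$ is small. Then $\xi\theta+zn(\theta)\in\cB_T$ whenever $|\xi|\le T/2$ and $z^2\le b/2$. There are $\gg1+\lambda^{-1}$ integers $y$ with $\lambda^2y^2\le b/2$, which gives the lower bound.
\end{proof}

\subsection{Exceptional points}\label{ss:exc}
From now on $Q$ is irrational. Fix a large absolute constant $B$, and put $\omega=\omega(T)$ and $W=\omega^B$. Call $T$ \emph{resonant} if $W^2\le T$. In that case, for large $T$, a unique form $F=F_T$ has $\omega_F(T)=\omega$, by \eqref{eq:unique}. Let $\cZ_T$ be the set of its primitive zeros $v$ with $\hat v\in\cS$ and $W\le\|v\|\le T/W$. If $T$ is not resonant, let $\cZ_T$ be empty. Define
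\[
\cE_T=\cE_Q\cup\bigcup_{v\in\cZ_T}\Pi_v .
\]

\begin{prop}\label{prop:exc}
As $T\to\infty$,
\[
\#(\Z^3\cap\cE_T\cap\cB'_T)=\tfrac12\sI_Q(a,b)T+\nu_{F_T}(\cB_T')\log T+o(T),
\]
where the middle term is omitted if $T$ is not resonant.
\end{prop}
\begin{proof}
We may assume that $T$ is resonant.

We first show that if $v\ne\pm v'$ are primitive zeros of norm at most $T/W$, then $\Pi_v\cap\Pi_{v'}$ misses $\cB_T'$. A common point would be of the form
\[
\xi\hat v+zn(\hat v)=\xi'\hat v'+z'n(\hat v'),\qquad |z|,|z'|\ll\omega^{1/2},\quad|\xi|,|\xi'|\asymp T.
\]
Applying $\bar F$ to $\xi\hat v-\xi'\hat v'$ gives $T^2|\bar F(\hat v,\hat v')|\ll\omega$. But $F(v,v')$ is a nonzero integer, so $|\bar F(\hat v,\hat v')|\ge W^2/(hT^2)$. Thus $W^2\ll\omega^2$, which is false for large $T$.

If $v_0$ generates a rational isotropic line of $Q$, then $|F(v_0)|\ll\omega^2\|v_0\|^2/T^2$, so $F(v_0)=0$ for large $T$. Likewise the normal of a rational degenerate plane of $Q$ is a zero of $F^\dagger$. By Lemma~\ref{lem:plane}, each line and plane of $\cE_Q$ therefore lies in some $\Pi_{v}$ with $\|v\|<W$. It follows that $\cE_Q$ and the planes $\Pi_v$, $v\in\cZ_T$, are pairwise disjoint inside $\cB'_T$. The set $\cE_Q$ contributes $\frac12\sI_Q(a,b)T+o(T)$.

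Fix $d$ and $y$, and put $z=hy/d$. Only the $O(\omega^{O(1)})$ pairs $(d,y)$ with $d^2\mid D$ and $|z|\ll\omega^{1/2}$ matter, both for the count and for $\nu_F(\cB_T')$. For $v\in\cZ_T$ with $d(v)=d$, the $y$-th line in Lemma~\ref{lem:plane} contains
\[
\frac1{\|v\|}\int_{-T}^T\mathbf 1_{\cB'_T}\big(\xi\hat v+zn(\hat v)\big)\,d\xi+O(1)
\]
integral points of $\cB'_T$. For fixed $\xi$, the set $\cI_\xi=\{\theta\in\cS:\xi\theta+zn(\theta)\in\cB'_T\}$ is semialgebraic of bounded complexity. So it is a union of $O(1)$ arcs. Lemma~\ref{lem:zeros} and partial summation give
\[
\sum_{v\in\cZ_T,\ d(v)=d,\ \hat v\in\cI_\xi}\frac1{\|v\|}=c(F,d)\,\mu(\cI_\xi)\log\frac T{W^2}+O\big(\omega^{O(1)}W^{-1/3}\big),
\]
and also $\#\cZ_T\ll\omega^{O(1)}T/W$. Integrate over $\xi$ using \eqref{eq:ruling}, and sum over $d$ and $y$. The planes $\Pi_v$ contribute
\[
\nu_F(\cB_T')\log(T/W^2)+O\big(\omega^{O(1)}W^{-1/3}T\big).
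\]
The error is $O(T/\omega)$ if $B$ is large enough. Finally, $\nu_F(\cB'_T)\log W\ll T\omega^{-1/8}\log\omega=o(T)$ by Proposition~\ref{prop:nu}.
\end{proof}

\section{Equidistribution for unbounded test functions}

Write $Q=Q_0\circ g$ and $t=\log T$.

\subsection{The modified height}
For $r\in[-1,1]$, let $\widehat\alpha_T(r)$ be the supremum of
\[
\operatorname{covol}\big(a_tu_rg(V\cap\Z^3)\big)^{-1}
\]
over the rational lines and planes $V$ that are not contained in $\cE_T$.

\begin{prop}[Uniform integrability]\label{prop:UI}
There is an absolute $\kappa>0$ such that, for every $L_0\ge1$,
\[
\limsup_{T\to\infty}\int_{\{\widehat\alpha_T\ge L_0\}}\widehat\alpha_T(r)\,dr\ll L_0^{-\kappa}.
\]
\end{prop}
\begin{proof}
Suppose that $V$ has covolume at most $1/L$ for some $r$. By Lemma~\ref{lem:vector} and \eqref{eq:dual}, its primitive generator $v$, or its primitive normal $u$, satisfies
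\begin{equation}\label{eq:short}
\|v\|\ll T/L,\ \ |Q(v)|\le L^{-2},\qquad\text{or}\qquad\|u\|\ll T/L,\ \ |Q^*(u)|\le L^{-2}.
\end{equation}
If $L=T/L_0$, the vector belongs to a fixed finite set. For large $T$ it is then a zero of $Q$ or $Q^*$, so $V\subset\cE_Q$. Thus $\widehat\alpha_T<T/L_0$ for large $T$. By a dyadic summation, it now suffices to prove that
\begin{equation}\label{eq:hattail}
|\{r:\widehat\alpha_T(r)\ge L\}|\ll L^{-1}m^{-\kappa},\qquad m=\min(L,T/L),
\end{equation}
for $1\le L\le T$ and large $T$.

Take $\kappa=10^{-5}/B$ and $R=m^\kappa$. By Proposition~\ref{prop:weak} we may assume that $R$ is large. Apply Theorem~\ref{thm:tail} to $g$ and to $Jg^*$. If (1) holds both times, we are done. Otherwise (2) gives a form $F$ with $\omega_F(T)\le R^{82}$; in the dual case we apply $\dagger$ to the form obtained. Then $W\le m^{1/1000}$, so $T$ is resonant, and $F=F_T$ by \eqref{eq:unique}.

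For a vector as in \eqref{eq:short}, the integer $F(v)$ or $F^\dagger(u)$ is $O(\omega^3L^{-2})$, and so it vanishes. By Lemma~\ref{lem:plane}, $V$ lies in $\Pi_v$ for a primitive zero $v$ with $\|v\|\ll\omega T/L$, and thus $\|v\|\le T/W$. If $V\not\subset\cE_T$, we must have $\|v\|<W$. The generator or normal of $V$ then has norm $O(W^2)$, which leaves $O(W^6)$ subspaces. By Lemma~\ref{lem:vector}, each accounts for a set of $r$ of measure $O((LT)^{-1/2})=O(L^{-1}m^{-1/2})$. This proves \eqref{eq:hattail}.
\end{proof}

\subsection{Siegel transforms}
We use two published results. Let $m_X$ be the invariant probability measure on $X$.

First, $Hg\Z^3$ is dense in $X$ because $Q$ is irrational \cite{DM89}. Shah's theorem \cite[Theorem 1.4]{Sha96} then says that, for every bounded interval $I$, the image of normalized Lebesgue measure on $I$ under $r\mapsto a_tu_rg\Z^3$ converges weakly to $m_X$ as $t\to\infty$.

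Second, for an integrable $f\ge0$ on $\R^3$, the function $\widetilde f(\Lambda)=\sum_{0\ne x\in\Lambda}f(x)$ satisfies $\int\widetilde f\,dm_X=\int f$ \cite{Sie45}.

\begin{prop}\label{prop:siegel}
Let $f\ge0$ be bounded and Riemann integrable, with compact support in $\{x_3\ne0\}$. Put
\[
\widehat f_T(r)=\sum_{w\in\Z^3\setminus\cE_T}f(a_tu_rgw).
\]
Then $\int_I\widehat f_T\,dr\to|I|\int f$ as $T\to\infty$, for every interval $I\subset[-1,1]$.
\end{prop}
\begin{proof}
Write $\Lambda_r=a_tu_rg\Z^3$. Fix a ball about $0$ containing the support of $f$, and consider the span of the points of $\Lambda_r$ in it. If the span is $\R^3$, there are $O(1)$ such points. If it is the image of a line or plane contained in $\cE_T$, then $\widehat f_T(r)=0$. In the remaining cases there are $O(\widehat\alpha_T(r))$ nonzero points. Hence
\begin{equation}\label{eq:lip}
\widehat f_T\ll1+\widehat\alpha_T .
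\end{equation}

We claim that $\widehat f_T(r)=\widetilde f(\Lambda_r)$ outside a set of measure $o(1)$. Suppose that $w\in\Z^3\cap\cE_T$ and that $x=a_tu_rgw$ is in the support of $f$. Then $\|w\|\gg T$. If $w$ is a multiple of the generator $v_0$ of an isotropic line of $Q$, then $\|a_tu_rgv_0\|\ll\|v_0\|/T=o(1)$.

Otherwise $w$ lies on one of the planes of $\cE_T$, with primitive normal $u$. We have $\|u\|=o(T)$ and $Q^*(u)=o(1)$, uniformly over these planes. This is clear for the planes of $\cE_Q$. For $\Pi_v$ it holds because $\|u\|\ll\omega T/W$ and $|Q^*(u)|\ll\omega\|u\|^2/T^2$. The vector $y=(a_tu_rg)^*u\in\Lambda_r^*$ satisfies
\[
|y_1|\ll\|u\|/T,\qquad y_2^2-2y_1y_3=Q^*(u),\qquad x\cdot y=0.
\]
The last relation gives $|y_3|\ll|y_1|+|y_2|$, and then the first two give $\|y\|=o(1)$. In both cases $\alpha(\Lambda_r)$ tends to infinity uniformly, so the claim follows from Proposition~\ref{prop:weak}.

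The function $\widetilde f$ is continuous $m_X$-almost everywhere. By the claim and Shah's theorem, for each $L_0$,
\[
\int_I\min(\widehat f_T,L_0)\,dr\longrightarrow|I|\int_X\min(\widetilde f,L_0)\,dm_X .
\]
Let $L_0\to\infty$, using \eqref{eq:lip}, Proposition~\ref{prop:UI} and Siegel's formula.
\end{proof}

\begin{prop}\label{prop:generic}
We have $\#\big((\Z^3\setminus\cE_T)\cap\cB'_T\big)=\tfrac12\sC_Q(b-a)T+o(T)$.
\end{prop}
\begin{proof}
Let $\cI\subset(-1,1)$ and $\cJ\subset\R\setminus\{0\}$ be compact intervals, and consider the box
\[
\mathcal D=\{x:\ a<Q_0(x)<b,\ \rho(x)\in\cI,\ x_3\in T\cJ\}.
\]
In the coordinates $(Q_0,\rho,x_3)$, Lebesgue measure has density $\frac12$. So $\mathcal D$ has volume $\frac12(b-a)|\cI||\cJ|T$.

Let $f(x)=|x_3|$ if $a<Q_0(x)<b$, $0\le x_2\le1$ and $x_3\in\cJ$, and let $f(x)=0$ otherwise. Then $\int f=\frac12(b-a)|\cJ|$. By \eqref{eq:action}, the function $r\mapsto f(a_tu_rx)$ vanishes unless $a<Q_0(x)<b$ and $x_3\in T\cJ$. In that case it is supported on an interval of length $1/|x_3|$ with endpoint $\rho(x)$, and has integral $1/T$. Apply Proposition~\ref{prop:siegel} to intervals slightly smaller and slightly larger than $\cI$. This gives
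\[
\#\{w\in\Z^3\setminus\cE_T:\ gw\in\mathcal D\}=\operatorname{vol}(\mathcal D)+o(T).
\]

Points of $\mathcal D$ satisfy $x=x_3\big(e(-\rho(x))+O(T^{-2})\big)$. So the part of $g\cB'_T$ with $\rho\in\cI$ can be squeezed between two unions of such boxes whose volumes differ by an arbitrarily small multiple of $T$. The number of boxes is independent of $T$. All of the above holds with $g$ replaced by any element of $Hg$, and finitely many such choices cover all directions on the cone. The count is therefore $\operatorname{vol}(\cB_T')+o(T)$, as required.
\end{proof}

\section{Proofs of the main theorems}

\subsection{Proof of Theorem~\ref{thm:count}}
The uniqueness statement follows from \eqref{eq:unique}. Put $\mathsf M=\sC_Q(b-a)+\sI_Q(a,b)$. Propositions~\ref{prop:exc} and~\ref{prop:generic} give
\begin{equation}\label{eq:shell}
\#(\Z^3\cap\cB_T')=\tfrac12\mathsf MT+\nu_{F_T}(\cB'_T)\log T+o(T).
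\end{equation}
The middle term is present only for resonant $T$, and is $O(T\omega(T)^{-1/8}\log T)$ by Proposition~\ref{prop:nu}. In particular $N_Q(a,b,T)\ll T\log T$ for large $T$. So we may sum \eqref{eq:shell} over $T_j=2^{-j}T$ with $2^j\le(\log T)^2$, and discard the smaller shells. For these $j$ and every $F$,
\[
(\log T)^{-4}\omega_F(T)\le\omega_F(T_j)\le\omega_F(T).
\]

If $\omega(T)>(\log T)^{20}$, then $\sR(T)=0$, and the middle terms add up to $O(T/\log T)$. Otherwise every $T_j$ is resonant, and $F_{T_j}$ is the form $F$ in \eqref{eq:resonance}. The middle terms then add up to
\[
\nu_F(\cB_T)\log T+O\Big(\frac T{\log T}+\sum_jj\,T_j\,\omega(T_j)^{-1/8}\Big)=\sR(T)+o(T).
\]
This proves the theorem. \qed

\subsection{Proof of Theorem~\ref{thm:criterion}}
For large $T_0$, the sets $\{T>T_0:\omega_F(T)<T^{1/3}\}$, $F\in\cF$, are open. They are disjoint by \eqref{eq:unique}, and bounded because $Q\ne\bar F$. So they do not cover any half-line, and $\sR(T)=0$ for arbitrarily large $T$. As $\sR\ge0$, this proves the formula for the lower limit.

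Let $F$ satisfy \eqref{eq:resonance}, and put $\eps=\|Q-\bar F\|$ and $S=\eps T^2$. Then $2\log T=\log(1/\eps)+\log S$, so Proposition~\ref{prop:nu} gives
\[
\sR(T)/T\ll\fc(F)\log^+(1/\eps)+\fc(F).
\]
Each $F$ satisfies \eqref{eq:resonance} only for bounded $T$. Hence $h(F)\to\infty$ and $\fc(F)\to0$ as $T\to\infty$. It follows that $\limsup\sR(T)/T\ll\beta(Q)$.

Now let $a<0<b$ and $\beta(Q)>0$. Choose $F_n$ with $h(F_n)\to\infty$ and $\fc(F_n)\log(1/\eps_n)\to\beta(Q)$, where $\eps_n=\|Q-\bar F_n\|$. Put $T_n=(c_1/\eps_n)^{1/2}$. Lemma~\ref{lem:weights} gives $h(F_n)\le(\log T_n)^5$ for large $n$, so $F_n$ satisfies \eqref{eq:resonance} at $T_n$. By Proposition~\ref{prop:nu},
\[
\sR(T_n)/T_n\gg\fc(F_n)\log T_n\gg\fc(F_n)\log(1/\eps_n).
\]
Thus $\limsup\sR(T)/T\gg\beta(Q)$. \qed

\subsection{Proof of Theorem~\ref{thm:exponent}}
The first two assertions follow from Lemma~\ref{lem:weights} and Theorem~\ref{thm:criterion}. For the last one we need many forms of maximal weight.

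\begin{lem}\label{lem:hecke}
There is $c_2>0$ with the following property. For every normalized $Q'$ with $\|Q'-Q_0\|\le1$ and every large prime $p$, there is $F\in\cF$ with
\[
h(F)=p^{4/3},\qquad c(F)=c(Q_0)h(F)^{-1/4},\qquad\|Q'-\bar F\|\ll p^{-c_2}.
\]
\end{lem}
\begin{proof}
The $p$-neighbours of $\Lambda\in X$ are the lattices $p^{-2/3}(\Z x+p\Lambda)$ with $x\in\mathbb P(\Lambda/p\Lambda)$. Let $\mathsf T_p$ be the operator that averages over them. By \cite[Theorem 1.1]{COU01}, its norm on the mean-zero functions in $L^2(X)$ is $O(p^{-c_0})$ for an absolute $c_0\in(0,1]$.

Write $Q'=Q_0\circ g'$ with $g'$ bounded. Let $\cO\subset G$ be a symmetric ball of radius $\eta=p^{-c_0/9}$ about the identity, and put $m=m_X(\cO\Z^3)\asymp\eta^8$. Then
\[
\langle\mathsf T_p\mathbf 1_{\cO g'\Z^3},\mathbf 1_{\cO\Z^3}\rangle=m^2+O(p^{-c_0}m)\gg m^2.
\]
Since $\mathsf T_p$ commutes with $G$, a proportion $\gg\eta^8$ of the neighbours of $\Z^3$ lie in $\cO^2g'\Z^3$. The proportion with $p\mid Q_0(x)$ is at most $1/p$. So there are $x$ with $p\nmid Q_0(x)$ and an integral matrix $\gamma$ such that $\gamma\Z^3=\Z x+p\Z^3$ and $p^{-2/3}\gamma\in\cO^2g'$.

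The form $F=Q_0\circ\gamma$ lies in $\cF$ and satisfies $\|Q'-\bar F\|\ll\eta$. It has $D_1=p^2$ and $D_2=1$. By \eqref{eq:jzero}, $\sigma_p(F)=p\,\sigma_p(Q_0)$, and the other local densities equal those of $Q_0$. Thus $c(F)=p^{-1/3}c(Q_0)$.
\end{proof}

Call the forms in Lemma~\ref{lem:hecke} \emph{special}, and put $\psi(F)=\exp(-h(F)^{1/4})$. We work near $Q_0$ in the five-dimensional manifold of normalized forms. There are $O(N^6)$ forms $\bar F$ in this region with $h(F)\le N$.

We construct special forms $F_n$, of increasing heights $h_n$, such that the open sets
\[
U_n=\{Q:\ \psi(F_n)<\|Q-\bar F_n\|<2\psi(F_n)\}
\]
satisfy $\overline{U_{n+1}}\subset U_n$ and
\begin{equation}\label{eq:avoid}
\|Q-\bar F\|\ge\psi(F)\qquad\text{for }Q\in U_n,\ \ h_1\le h(F)\le h_n .
\end{equation}
Any special $F_1$ of large height near $Q_0$ will do, by Lemma~\ref{lem:sep}(1).

Suppose that $F_n$ has been chosen, and write $\psi_n=\psi(F_n)$. Consider the balls of radius $2\psi(F)$ about the forms $\bar F$ with $h(F)>h_n$. Those with $h(F)\le\psi_n^{-1/3}$ miss $U_n$, by Lemma~\ref{lem:sep}(1). The others have total volume much smaller than $\operatorname{vol}(U_n)\asymp\psi_n^5$. Using also the Borel--Cantelli lemma, we find $Q'\in U_n$ outside all these balls such that $\|Q'-\bar F\|\gg_{Q'}h(F)^{-2}$ for every $F$.

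Let $F_{n+1}$ be given by Lemma~\ref{lem:hecke} for this $Q'$ and a very large prime $p$. Then $\overline{U_{n+1}}\subset U_n$. Let $Q\in U_{n+1}$, and let $F\ne F_{n+1}$ have $h_n<h(F)\le h_{n+1}$. If $h(F)\le p^{c_2/3}$, then
\[
\|Q-\bar F\|\ge\tfrac12\|Q'-\bar F\|\ge\psi(F).
\]
Otherwise Lemma~\ref{lem:sep}(1) gives $\|Q-\bar F\|\gg p^{-8/3}$, which is much larger than $\psi(F)$. This proves \eqref{eq:avoid} for $n+1$.

The form $Q\in\bigcap_nU_n$ is irrational by Lemma~\ref{lem:sep}(1). For this $Q$ the quantity \eqref{eq:quarter} equals $1$, and $0<c(Q_0)\le\beta(Q)<\infty$. Theorem~\ref{thm:criterion} completes the proof. \qed

\begin{thebibliography}{LMWY25}

\bibitem[BP89]{BP89} E.~Bombieri and J.~Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. \textbf{59} (1989), 337--357.

\bibitem[BHB05]{BHB05} T.~D.~Browning and D.~R.~Heath-Brown, \emph{Counting rational points on hypersurfaces}, J. Reine Angew. Math. \textbf{584} (2005), 83--115.

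\bibitem[Cas55]{Cas55} J.~W.~S.~Cassels, \emph{Bounds for the least solutions of homogeneous quadratic equations}, Proc. Cambridge Philos. Soc. \textbf{51} (1955), 262--264.

\bibitem[COU01]{COU01} L.~Clozel, H.~Oh and E.~Ullmo, \emph{Hecke operators and equidistribution of Hecke points}, Invent. Math. \textbf{144} (2001), 327--351.

\bibitem[DM89]{DM89} S.~G.~Dani and G.~A.~Margulis, \emph{Values of quadratic forms at primitive integral points}, Invent. Math. \textbf{98} (1989), 405--424.

\bibitem[DM93]{DM93} S.~G.~Dani and G.~A.~Margulis, \emph{Limit distributions of orbits of unipotent flows and values of quadratic forms}, Adv. Soviet Math. \textbf{16} (1993), 91--137.

\bibitem[Dav51]{Dav51} H.~Davenport, \emph{On a principle of Lipschitz}, J. London Math. Soc. \textbf{26} (1951), 179--183.

\bibitem[EMM98]{EMM98} A.~Eskin, G.~Margulis and S.~Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. \textbf{147} (1998), 93--141.

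\bibitem[EMM05]{EMM05} A.~Eskin, G.~Margulis and S.~Mozes, \emph{Quadratic forms of signature $(2,2)$ and eigenvalue spacings on rectangular $2$-tori}, Ann. of Math. \textbf{161} (2005), 679--725.

\bibitem[HB22]{HB22} D.~R.~Heath-Brown, \emph{The distribution of rational points on conics}, arXiv:2203.13889.

\bibitem[Kim24]{Kim24} W.~Kim, \emph{Moments of Margulis functions and indefinite ternary quadratic forms}, arXiv preprint, March 2024.

\bibitem[KO26]{KO26} W.~Kim and H.~Oh, \emph{Quantitative Oppenheim in signature $(2,2)$ via determinant values}, arXiv:2607.18037.

\bibitem[KM98]{KM98} D.~Kleinbock and G.~A.~Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. \textbf{148} (1998), 339--360.

\bibitem[LMWY25]{LMWY25} E.~Lindenstrauss, A.~Mohammadi, Z.~Wang and L.~Yang, \emph{Effective equidistribution in rank 2 homogeneous spaces and values of quadratic forms}, arXiv:2503.21064.

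\bibitem[Mar89]{Mar89} G.~A.~Margulis, \emph{Discrete subgroups and ergodic theory}, in Number theory, trace formulas and discrete groups (Oslo, 1987), Academic Press, 1989, 377--398.

\bibitem[OS14]{OS14} H.~Oh and N.~Shah, \emph{Limits of translates of divergent geodesics and integral points on one-sheeted hyperboloids}, Israel J. Math. \textbf{199} (2014), 915--931.

\bibitem[Sha96]{Sha96} N.~Shah, \emph{Limit distributions of expanding translates of certain orbits on homogeneous spaces}, Proc. Indian Acad. Sci. Math. Sci. \textbf{106} (1996), 105--125.

\bibitem[Sie45]{Sie45} C.~L.~Siegel, \emph{A mean value theorem in geometry of numbers}, Ann. of Math. \textbf{46} (1945), 340--347.

\bibitem[Sof14]{Sof14} E.~Sofos, \emph{Uniformly counting rational points on conics}, Acta Arith. \textbf{166} (2014); arXiv:1305.0374.

\end{thebibliography}

\end{document}
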